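\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ball}{\mathbb B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Acal}{\mathcal A}
\newcommand{\ChatS}{\widehat C_{\rm S}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Fast Controls on Hyperbolic Surfaces]{Optimal Cost of Fast Controls for the Schr\"odinger Equation on Compact Hyperbolic Surfaces}
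\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact hyperbolic surface, the Schr\"odinger equation is known to be
observable from every nonempty open set $\omega$ in every time $T>0$. We
determine the order of growth of the best observability constant $C(T)$.
If $\omega$ is not dense, then
$$
e^{c/T}\le C(T)\le e^{C/T},\qquad 0<T\ll1.
$$
The upper bound is the new part, and it needs no geometric control
condition. It rests on a quantitative unique continuation estimate for
waves, in which observing the frequency $R$ during $[-\tau,\tau]$ has a
cost with exponent $CRe^{-2\tau}$. We prove this estimate by placing
finite-order cutoffs in the gaps of the set of unobserved geodesics and
applying a fractal uncertainty principle with exponentially small errors.

For all smooth Anosov surfaces we obtain the upper bound with an additional
logarithm in the exponent. We also show that, on hyperbolic surfaces, the
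optimal prefactor for stabilization at rate $\delta$ has logarithm of order
$\sqrt\delta$.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:introduction}

Let $M$ be a compact, connected, oriented, smooth Riemannian surface
without boundary. We deal with two classes of such surfaces:
\begin{enumerate}[label=\rm(\roman*)]
\item \emph{hyperbolic surfaces}, whose curvature is identically $-1$;
\item \emph{Anosov surfaces}, whose geodesic flow is an Anosov flow.
\end{enumerate}
The second class contains every surface of negative curvature, and hence
contains the first. Given a nonempty open set $\omega\subset M$, the
control system under study is
\begin{equation}\label{eq:schrodinger}
\begin{cases}
\partial_ty(t,x)=i\Delta y(t,x)+\one_\omega(x)f(t,x),
&(t,x)\in(0,T)\times M,\\
y(0,x)=y_0(x),&x\in M,
\end{cases}
\end{equation}
where $\Delta$ is the Laplace--Beltrami operator. We write $\norm{\cdot}$
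for the norm of $L^2(M)$, and put
\[
P:=-\Delta,\qquad U(t):=e^{-itP},\qquad B:=\one_\omega .
\]
Let $C(T)\in(0,+\infty]$ be the smallest constant in the observability
inequality
\begin{equation}\label{eq:observability}
\norm{u}^2\le C(T)\int_0^T\norm{BU(t)u}^2\,dt,
\qquad u\in L^2(M).
\end{equation}
By duality, $C(T)^{1/2}$ is the cost of controlling \eqref{eq:schrodinger}
in time $T$.

The finiteness of $C(T)$ is well understood in this setting.
Lebeau~\cite{Lebeau1992} proved it under the geometric control condition,
which requires every sufficiently long geodesic to meet $\omega$. In
negative curvature, Anantharaman and Rivi\`ere~\cite{AR2012} allowed a thin
set of unobserved geodesics. Building on Dyatlov and Jin~\cite{DJ2018},
Jin~\cite{Jin2018} showed that on a hyperbolic surface $C(T)<+\infty$ for
every $\omega$ and every $T>0$. Dyatlov, Jin and
Nonnenmacher~\cite{DJN2022} extended this to Anosov surfaces. Later
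extensions treat measurable sets of times~\cite{BurqZhu2025}, noncompact
covers~\cite{FGW2026} and rough potentials~\cite{WZZ2026}.

Our problem is to find the growth of $C(T)$ as $T\to0$.
Miller~\cite{Miller2004} proved that $C(T)\ge e^{c/T}$ whenever $\omega$ is
not dense. He proved the matching bound $C(T)\le e^{C/T}$ under the
geometric control condition, and for product configurations built from it.
On a hyperbolic surface this condition fails as soon as $\omega$ misses one
closed geodesic, and the theorems of \cite{Jin2018,DJN2022} give no rate.
In flat geometries, explicit rates have been obtained by combining a
high-frequency estimate with quantitative unique continuation at low
frequencies; see Su, Sun and Yuan~\cite{SSY2025}, Green and
Kleinhenz~\cite{GK2026}, and Le~Balc'h and Yu~\cite{LBY2026}. This method
gives $\exp(CT^{-2})$ under geometric control in \cite{GK2026}, and an
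iterated exponential on tori in \cite{LBY2026}. For an arbitrary open
subset of a negatively curved surface, we know of no earlier explicit upper
bound for $C(T)$.

The main theorem says that Miller's rate holds on hyperbolic surfaces
however large the set of unobserved geodesics is.

\begin{theorem}\label{thm:main}
Let $M$ be a hyperbolic surface and let $\omega\subset M$ be any nonempty
open set. There are $C,T_0>0$ such that
\begin{equation}\label{eq:main-upper}
C(T)\le e^{C/T},\qquad 0<T\le T_0 .
\end{equation}
If $\overline\omega\ne M$, then also $C(T)\ge e^{c/T}$ for some $c>0$ and
all small $T$, so that
\[
\log C(T)\asymp\frac1T\qquad\text{as }T\to0 .
\]
\end{theorem}

In variable curvature, a shorter argument gives the same rate up to a
logarithm.

\begin{theorem}\label{thm:anosov}
Let $M$ be an Anosov surface and let $\omega\subset M$ be any nonempty open
set. There are $C,T_0>0$ such that
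\[
C(T)\le\exp\Bigl(\frac CT\log\frac1T\Bigr),\qquad 0<T\le T_0 .
\]
\end{theorem}

\begin{remark}\label{rem:main}
We comment on the difficulty, the method and the scope of these results.
\begin{enumerate}[label=\rm(\roman*)]
\item
A solution of frequency $R$ travels a distance of order $RT$ in time $T$.
The high-frequency estimate of \cite{DJ2018,DJN2022} is effective when this
distance exceeds a multiple of $\log R$. The Lebeau--Robbiano spectral
inequality applies at every frequency, but it costs $e^{CR}$. These two
tools give Theorem~\ref{thm:anosov}. Neither gives \eqref{eq:main-upper} in
the range
\begin{equation}\label{eq:middle-range}
\frac1T\ll R\ll\frac1T\log\frac1T ,
\end{equation}
and most of the paper is devoted to this range.

\item
Our starting point is an idea of Huang, Quan and Wang~\cite{HQW2026}, who
studied stabilization prefactors in flat geometries. They place an
Ehrenpreis cutoff in a hole of the control region. Locality gives an exact
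identity along a finite chain of derivatives, and optimizing the length of
the chain gives a sharp exponential \emph{lower} bound. For their upper
bound they assume an estimate of the form \eqref{eq:main-upper}. We use
their device to \emph{prove} such an estimate, by exchanging the roles of
the two regions. Our cutoffs sit in the holes of the set of geodesics which
miss $\omega$, and the chain is a sequence of about $1/T$ integrations by
parts.

\item
We do not know whether the logarithm in Theorem~\ref{thm:anosov} can be
removed. Our treatment of the range \eqref{eq:middle-range} uses the exact
plane waves of the hyperbolic plane. We also do not determine the best
constants $c$ and $C$ in Theorem~\ref{thm:main}.
\end{enumerate}
\end{remark}

The range \eqref{eq:middle-range} is handled through the wave equation. Let
$M$ be hyperbolic, and set
\[
D:=\bigl(P-\tfrac14\bigr)_+^{1/2},\qquad
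\Pi_R:=\one_{[R-1,R+1]}(D).
\]
Let $H^1_*$ consist of the functions in $H^1(M)$ which are orthogonal to
all eigenfunctions of $P$ with eigenvalue less than $1/4$. For
$u\in H^1_*$, the function $V(t)=e^{itD}u$ solves
\begin{equation}\label{eq:wave}
\bigl(\partial_t^2-\Delta-\tfrac14\bigr)V=0 .
\end{equation}
We measure its size on $\omega$ by
\[
\Ocal_\tau(u):=\sup_{|t|\le\tau}
\bigl(\norm{BV(t)}+\norm{B\partial_tV(t)}\bigr).
\]

\begin{theorem}\label{thm:wave}
Let $M$ be a hyperbolic surface and let $\omega\subset M$ be any nonempty
open set. There are $C,\tau_0>0$ such that, for all $\tau\ge\tau_0$,
$R\ge2$ and $u\in H^1_*$,
\begin{equation}\label{eq:wave-main}
\norm{\Pi_Ru}\le CR^6\Bigl(
\exp\bigl(CRe^{-2\tau}\bigr)\,\Ocal_\tau(u)
+\exp\bigl(-Re^{-2\tau}\bigr)\norm{u}_{H^1}\Bigr).
\end{equation}
\end{theorem}

\begin{remark}\label{rem:wave}
$(i)$ On a general compact manifold, Laurent and L\'eautaud~\cite{LL2019}
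showed that waves of frequency $R$ are observed in a fixed large time at
the cost $e^{\kappa R}$. In Theorem~\ref{thm:wave} the rate $\kappa$
decreases exponentially with the observation time, and the constants are
uniform in $R$ and $\tau$.

$(ii)$ Several ingredients of the proof come from earlier work. Dyatlov and
Jin~\cite{DJ2018} derived the porosity of the unobserved set from the
horocycle flow. Proposition~\ref{prop:uncertainty} follows the scheme of
Bourgain and Dyatlov~\cite{BD2018}, which combines a multiplier adapted to
a fractal set with a harmonic measure estimate. We construct the multiplier
in the manner of Jin and Zhang~\cite{JZ2020} and of Cohen~\cite{Cohen2023}.
The function $f$ in \eqref{eq:f-definition} is a smoothed form of the
translation representation of Lax and Phillips~\cite{LP1979}. What we add
is a version of this strategy with exponentially small errors, which works
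for times much shorter than $\log R$.
\end{remark}

\section{Proofs of the main theorems}

We introduce the cutoffs and prove the lower bound in
Subsection~\ref{sec:lower}. The estimate for waves occupies
Subsection~\ref{sec:waves}. Subsection~\ref{sec:ranges} treats the low,
intermediate and high frequencies of the Schr\"odinger equation, and
Subsection~\ref{sec:proofs} assembles the three theorems.

We write $\widehat v(\xi)=\int_\R v(x)e^{-ix\xi}\,dx$. The hyperbolic upper
half-plane is denoted by $\Hy$, its distance by $d$, and its balls by
$\Ball(z,\rho)$. Its Laplacian is $y^2(\partial_x^2+\partial_y^2)$, and
integrals over $\Hy$ are taken with respect to hyperbolic area. A
\emph{covering} is a Riemannian covering map $\varpi:\Hy\to M$. Unless
stated otherwise, $C$ denotes constants depending only on $M$ and $\omega$.

\subsection{Finite-order cutoffs and the lower bound}
\label{sec:lower}

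For an integer $n\ge1$ and $a,\Lambda>0$, let
\[
\Ccal_n(a,\Lambda):=\bigl\{v\in C^n(\R):\
\operatorname{supp}v\subset[-a,a],\ \
|v^{(k)}|\le\Lambda^k\ \text{ for }0\le k\le n\bigr\}.
\]
Two elementary facts will be used repeatedly.
\begin{enumerate}[label=\rm(F\arabic*)]
\item If $|v_j^{(k)}|\le\Lambda_j^k$ for $j=1,2$ and $0\le k\le n$, then
$|(v_1v_2)^{(k)}|\le(\Lambda_1+\Lambda_2)^k$ for $0\le k\le n$.
\item If $v\in\Ccal_n(a,\Lambda)$, its Taylor polynomial of degree $n$ at
$x\in\R$ has modulus at most $e^{\Lambda|z-x|}$ at every $z\in\C$.
\end{enumerate}
The cutoffs below are due to Ehrenpreis; see also
\cite[Sections~1.3 and~8.4]{HormanderI}.

\begin{lemma}\label{lem:cutoff}
For $a>0$ and $n\ge1$, there is a smooth even function
$\chi_{a,n}\in\Ccal_n(a,8n/a)$ which equals $1$ on $[-a/2,a/2]$ and is
nonincreasing on $[0,\infty)$.
\end{lemma}

\begin{proof}
Convolve $\one_{[-3a/4,3a/4]}$ with a smooth even probability density
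supported in $[-a/8,a/8]$, and with $n$ copies of the uniform probability
density on $[-a/(8n),a/(8n)]$. The derivative of each uniform density is a
measure of total variation $8n/a$. To bound a derivative of order $k\le n$,
put one derivative on each of $k$ such factors. For $x\ge0$, the function
equals the mass of $[x-3a/4,\infty)$ under a probability measure supported
in $[-a/4,a/4]$. This gives the remaining properties.
\end{proof}

The next lemma is the hyperbolic counterpart of
\cite[Lemma~2.3]{HQW2026}.

\begin{lemma}\label{lem:chain}
Let $M$ be hyperbolic and $\overline\omega\ne M$. There is $C_0\ge1$ such
that, for every integer $n\ge1$, some
$\phi_n\in C_c^\infty(M\setminus\overline\omega)$ satisfies
\[
\norm{\phi_n}=1,\qquad\norm{\Delta^n\phi_n}\le(C_0n)^{2n}.
\]
\end{lemma}

\begin{proof}
Choose a covering and $a\in(0,1/2]$ so that a neighborhood of the square
$\{|x|\le a,\ |y-1|\le a\}$ is mapped injectively into
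$M\setminus\overline\omega$. In this chart let
$\phi=\chi_{a,2n}(x)\chi_{a,2n}(y-1)$.

The value of $\Delta^n\phi$ at a point of the square does not change if
both factors are replaced by their Taylor polynomials of degree $2n$ at
that point. On the complex polydisc of radius $1$ around the point, the
product of these polynomials is bounded by $e^{32n/a}$, by (F2), and
$|y|\le3$. By Cauchy's inequalities, one application of
$y^2(\partial_x^2+\partial_y^2)$ multiplies the bound by at most $36n^2$ if
the radius is reduced by $1/n$. Hence
$|\Delta^n\phi|\le(36e^{32/a}n^2)^n$. Since $\phi=1$ on a fixed square,
$\norm{\phi}$ is bounded below independently of $n$. Take
$\phi_n=\phi/\norm{\phi}$.
\end{proof}

The following bound is due to Miller~\cite{Miller2004}. The chain gives a
short proof of it.

\begin{proposition}\label{prop:lower}
Let $M$ be hyperbolic and $\overline\omega\ne M$. There is $c>0$ such that
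$C(T)\ge e^{c/T}$ for all small $T>0$.
\end{proposition}

\begin{proof}
Let $n=\lfloor(e^2C_0^2T)^{-1}\rfloor$. By locality, $B\Delta^j\phi_n=0$
for all $j\ge0$. Taylor's formula therefore gives
\[
\norm{BU(t)\phi_n}\le\frac{T^n}{n!}\norm{\Delta^n\phi_n}
\le(eC_0^2nT)^n\le e^{-n},\qquad0\le t\le T .
\]
Inserting $\phi_n$ in \eqref{eq:observability}, we get
$C(T)\ge e^{2n}/T$.
\end{proof}

\subsection{An uncertainty principle and the estimate for waves}
\label{sec:waves}

The plan is the following. We lift a wave to $\Hy$ and pair it with plane
waves, which gives a function $f$ of one boundary variable. Testing $f$
against a cutoff of order $n$ amounts to testing the wave against a packet
concentrated in a small ball, up to an error $e^{-n}$. When this ball lies
over $\omega$, the result is controlled by the observation. At positive
times this shows that $f$ is small in certain holes. At negative times it
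shows that the Fourier transform of a truncation of $f$ is small in holes
of many sizes. An uncertainty principle then forces an average of $f$ to be
small.

\subsubsection{The uncertainty principle on the real line}

Fix $\nu,\sigma\in(0,1)$. For a large integer $J$, we use the notation
\begin{equation}\label{eq:Kq}
K:=4^J,\qquad q:=\lfloor\sigma K/12\rfloor,\qquad
\mu(y):=\min\Bigl\{1,\frac K{3|y|}\Bigr\}.
\end{equation}
An interval $I$ is called \emph{$(K,Q)$-admissible} if
\[
I\subset[-K,K],\qquad|I|\ge K^{1/4},\qquad I\subset[-Q|I|,Q|I|].
\]

\begin{lemma}\label{lem:multiplier}
For every $A\ge1$ there are $Q,J_1\ge1$, depending only on $\nu,\sigma,A$,
with the following property. Let $J\ge J_1$ and $Y\subset\R$. Suppose that
every $(K,Q)$-admissible interval $I$ contains an interval of length
$\nu|I|$ disjoint from $Y$. Then there is an entire function $m$ of
exponential type at most $\sigma$ such that $m(0)=1$ and
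\begin{align}
|m(y)|&\le K^4\mu(y)^{q+2},&&y\in\R,\label{eq:m-global}\\
|m(y)|&\le K^4e^{-A|y|/J},&&y\in Y,\ \ \sqrt K\le|y|\le K.
\label{eq:m-Y}
\end{align}
\end{lemma}

\begin{proof}
We first cover $Y$. Let $C_1$ be the absolute constant in
\eqref{eq:H-gradient} below, and let $L=\lceil3/\nu\rceil$. Choose an
integer $k\ge1$ such that
\[
\beta:=(1-1/L)^k\le\frac{\sigma}{8C_1A},
\]
and put $\eta=L^{-k}$ and $Q=2/\eta$. We take $J_1$ so large that
$\eta2^J\ge K^{1/4}$, $\beta\eta J\ge1$ and $q\ge5$ for $J\ge J_1$.

Let $J\le j<2J$. Every subinterval of $\pm[2^j,2^{j+1}]$ of length at least
$\eta2^j$ is admissible. If we cut it into $L$ equal closed pieces, one
piece therefore misses $Y$. Discard that piece and repeat with the others.
After $k$ generations we obtain a family $\mathcal I_j$ of $2\beta/\eta$
nonoverlapping intervals of length $\eta2^j$. They lie in
$\{2^j\le|y|\le2^{j+1}\}$ and cover the part of $Y$ in this set.

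Next we build a subharmonic weight. Fix $\psi\in C_c^\infty(-1,1)$ with
$\psi\ge0$ and $\psi=1$ on $[-1/2,1/2]$. Its Poisson extension $\Psi$ to
$\{\im z\ge0\}$ is nonnegative and smooth up to the boundary, and
$|\nabla\Psi(z)|=O((1+|z|)^{-2})$. With $c_I$ the center of $I$, set
\[
H(z):=\sum_{j=J}^{2J-1}\sum_{I\in\mathcal I_j}
|I|\,\Psi\Bigl(\frac{z-c_I}{|I|}\Bigr).
\]
For $x\in\R$, the sum $\sum_{I\in\mathcal I_j}(1+|x-c_I|/|I|)^{-2}$ is
bounded by an absolute constant. If $|x|\notin(2^{j-1},2^{j+2})$, then
$|x-c_I|\ge2^{j-1}$ for $I\in\mathcal I_j$, and the sum is at most
$(2\beta/\eta)(2\eta)^2=8\beta\eta$. This covers all but at most three
values of $j$. Hence, with an absolute constant $C_1$,
\begin{equation}\label{eq:H-gradient}
|\nabla H|\le C_1(1+\beta\eta J)\le2C_1\beta\eta J .
\end{equation}
Define
\[
\varphi(z):=\frac\sigma2|\im z|
-\frac{\sigma}{4C_1\beta\eta J}\,H\bigl(\re z+i|\im z|\bigr),
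\qquad z\in\C .
\]
This function is continuous, even in $\im z$, and harmonic off $\R$. By
\eqref{eq:H-gradient}, its upward derivative on $\R$ is nonnegative, so it
is subharmonic. It is also $1$-Lipschitz, and it satisfies $\varphi(0)=0$
and $\varphi(z)\le\sigma|\im z|/2$. If $y\in I\in\mathcal I_j$, then
$H(y)\ge\eta2^j\ge\eta|y|/2$. Thus
\begin{equation}\label{eq:phi-Y}
\varphi(y)\le-A|y|/J,\qquad y\in Y,\ \ \sqrt K\le|y|\le K .
\end{equation}

It remains to pass to an entire function. By H\"ormander's theorem
\cite[Theorem~4.4.2]{HormanderSCV}, for subharmonic $\varphi$ the equation
$\bar\partial g=g_0$ has a solution with
\[
\int_\C|g|^2e^{-2\varphi}(1+|z|^2)^{-2}\le\int_\C|g_0|^2e^{-2\varphi},
\]
provided that the right-hand side is finite. Take
$g_0=z^{-1}\bar\partial\psi_0$, where $\psi_0$ is a fixed smooth function
supported in the unit disc and equal to $1$ near $0$. Then $F:=\psi_0-zg$
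is entire, and $F(0)=1$ because $g$ is holomorphic near $0$. Moreover,
$\int_\C|F|^2e^{-2\varphi}(1+|z|^2)^{-3}$ is bounded by an absolute
constant. The mean value inequality on unit discs and the Lipschitz bound
for $\varphi$ give
\[
|F(z)|\le C_2(1+|z|)^3e^{\varphi(z)},
\]
with $C_2$ absolute. Put
\[
m(z):=F(z)\Bigl(\frac{\sin(3z/K)}{3z/K}\Bigr)^{2q}.
\]
Its type is at most $\sigma/2+6q/K\le\sigma$. For real $y$ we have
$(1+|y|)\mu(y)\le K$, and so
$|m(y)|\le C_2K^3\mu(y)^{2q-3}e^{\varphi(y)}$. Increase $J_1$ so that
$K\ge C_2$. Then \eqref{eq:m-global} follows from $\varphi\le0$ on $\R$ and
$q\ge5$, and \eqref{eq:m-Y} follows from \eqref{eq:phi-Y}.
\end{proof}

We use the $N$th power of this multiplier. In this way all gains and losses
are exponential in $N$, while $K$ stays fixed.

\begin{proposition}[Uncertainty principle with exponential errors]
\label{prop:uncertainty}
Let $\nu,\sigma\in(0,1)$ and $\ell_0\ge1$. There are $Q,J_0\ge1$, depending
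only on these numbers, for which the following holds. Let $J\ge J_0$ and
$N\ge1$ be integers, let $K,q$ be given by \eqref{eq:Kq}, and put $n=qN$.
Let $h$ be continuous and supported in $[-K,K]$, with $|h|\le1$. Assume:
\begin{enumerate}[label=\rm(\alph*)]
\item every interval of length $\ell_0$ contains an interval of length
$\nu\ell_0$ all of whose points $x_1$ satisfy
\[
\Bigl|\int_\R h(x)v(x-x_1)\,dx\Bigr|\le e^{-n},
\qquad v\in\Ccal_n(\sigma,KN);
\]
\item every $(K,Q)$-admissible interval $I$ contains an interval of length
$\nu|I|$ all of whose points $y$ satisfy $|\widehat h(Ny)|\le e^{-n}$.
\end{enumerate}
Then $\bigl|\int_\R h\bigr|\le e^{-N}$.
\end{proposition}

\begin{proof}
Let $A=4C_3\ell_0$, where $C_3\ge1$ is the absolute constant in
\eqref{eq:harmonic-measure} below. Let $Q,J_1$ be given by
Lemma~\ref{lem:multiplier}, and put $\theta=A/J$. We take $J_0\ge J_1$ so
large that $\theta\le\nu$, $\theta K\le q$ and $q\ge5$ for $J\ge J_0$.
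By (b), the lemma applies to
\[
Y:=\{y\in\R:|\widehat h(Ny)|>e^{-n}\}.
\]
With the resulting function $m$, define
\[
\kappa(x):=\frac N{2\pi}\int_\R m(y)^Ne^{iNxy}\,dy,\qquad
g:=\kappa*h,\qquad
Z:=NK^{4N+2}e^{\theta N\sqrt K}.
\]
We have $\widehat\kappa(Ny)=m(y)^N$. By the Paley--Wiener theorem,
$\kappa$ is supported in $[-\sigma,\sigma]$. Hence
\begin{equation}\label{eq:g-support}
\operatorname{supp}g\subset[-2K,2K],\qquad\int_\R g=\int_\R h .
\end{equation}

We first bound $g$ in the holes. By \eqref{eq:m-global},
$|m|^N\le K^{4N}\mu^{n+2}$ on $\R$. Since $|y|\mu(y)\le K$ and
$\int_\R\mu^2=4K/3$, it follows that $|\kappa^{(k)}|\le Z(KN)^k$ for
$k\le n$. Thus $\kappa(-\,\cdot)/Z\in\Ccal_n(\sigma,KN)$, and
\begin{equation}\label{eq:g-holes}
|g|\le Ze^{-n}\quad\text{on the intervals provided by (a)}.
\end{equation}

We next show that $g$ is close to a function which is bounded in a strip.
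We claim that
\[
|\widehat g(Ny)|\le2K^{4N+1}e^{\theta N(\sqrt K-|y|)},\qquad|y|\le K .
\]
For $|y|\le\sqrt K$ this follows from \eqref{eq:m-global} and
$|\widehat h|\le2K$. For the other $y\in Y$ it follows from \eqref{eq:m-Y}.
For $y\notin Y$ it follows from \eqref{eq:m-global} and
$n\ge\theta NK$. Consequently the entire function
\[
g_1(z):=\frac N{2\pi}\int_{-K}^K\widehat g(Ny)e^{iNzy}\,dy
\]
satisfies $|g_1|\le Z$ in the strip $|\im z|\le\theta$. For $|y|>K$ we have
$|\widehat g(Ny)|\le2K^{4N+1}3^{-n}\mu(y)^2$, and therefore
\begin{equation}\label{eq:g-g1}
|g-g_1|\le Ze^{-n}\quad\text{on }\R .
\end{equation}

We now propagate the smallness out of the holes. Fix $x\in\R$. By
\eqref{eq:g-holes}, \eqref{eq:g-g1} and $\theta\le\nu\ell_0$, there is
$x_1$ with $|x-x_1|\le\ell_0$ such that $|g_1|\le2Ze^{-n}$ on the segment
$S=[x_1-\theta/4,x_1+\theta/4]$. Let $\mathfrak h$ be the harmonic measure
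of $S$ in $\{|\im z|<\theta\}\setminus S$, extended by $1$ on $S$. By
scaling, $\mathfrak h$ is bounded below by a positive absolute constant on
the disc $|z-x_1|\le\theta/2$. If $x'$ is real and $|x'-x_1|\ge\theta/2$,
Harnack's inequality in the disc of radius $\theta/4$ around $x'$ gives
$\mathfrak h(x'\pm\theta/8)\ge\mathfrak h(x')/3$. After at most
$8\ell_0/\theta$ steps we obtain
\begin{equation}\label{eq:harmonic-measure}
\mathfrak h(x)\ge e^{-C_3\ell_0/\theta}=e^{-J/4}\ge K^{-1/4},
\end{equation}
with $C_3$ absolute. The two-constants theorem gives
$|g_1(x)|\le2Ze^{-n\mathfrak h(x)}$. Hence
$|g|\le3Z\exp(-qNK^{-1/4})$ on $\R$. By \eqref{eq:g-support},
\[
\Bigl|\int_\R h\Bigr|\le12KZ\exp\bigl(-qNK^{-1/4}\bigr)
\le\exp\Bigl(N\bigl(4+7\log K+\sqrt K-qK^{-1/4}\bigr)\Bigr).
\]
Since $qK^{-1/4}\sim\sigma K^{3/4}/12$ as $J\to\infty$, the right-hand side
is at most $e^{-N}$ when $J_0$ is large enough.
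\end{proof}

\subsubsection{Wave packets in the hyperbolic plane}

For $b\in\R$ and $z\in\Hy$, let
\[
\gamma_b(z):=\frac z{1+bz},\qquad
p(z,b):=\im\gamma_b(z)=\frac{\im z}{|1+bz|^2}.
\]
The maps $\gamma_b$ form a one-parameter group of isometries, and
\begin{equation}\label{eq:p-identities}
p(\gamma_{b'}(z),b)=p(z,b+b'),\qquad
p(az,b)=a\,p(z,ab)\quad(a>0).
\end{equation}
For any smooth $G$, the function $y^{1/2}G(\log y-t)$ solves
\eqref{eq:wave} on $\Hy$. Hence so does the plane wave
$p(z,b)^{1/2}G(\log p(z,b)-t)$. The next lemma localizes superpositions of
plane waves whose amplitudes are finite-order cutoffs.

\begin{lemma}\label{lem:packet}
For $0<\rho\le1$ and $Q\ge1$, there is $\eps=\eps(\rho,Q)\in(0,1/10]$ with
the following property. Let $1\le n\le\eps R$, let $x_0\in[-Q,Q]$, and let
$v,\vartheta\in\Ccal_n(\eps,\eps R)$. Then the function
\begin{equation}\label{eq:packet}
w(z):=\int_\R v(b)\,e^{2iRx_0b}\,p(z,b)^{\frac12+iR}\,
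\vartheta\bigl(\log p(z,b)\bigr)\,db
\end{equation}
satisfies $|w|\le1$ on $\Hy$, and $|w|\le e^{-n}$ outside
$\Ball(x_0+i,\rho)$.
\end{lemma}

\begin{proof}
The first bound holds because $|w|\le2\eps e^{\eps/2}$. For the second,
choose $\eps\le\rho/4$ so small that
$d(\gamma_b(x_0+i),x_0+i)\le\rho/2$ whenever $|b|\le\eps$ and $|x_0|\le Q$.
Fix $z$ with $d(z,x_0+i)\ge\rho$, and write $w(z)=\int e^{iR\phi}a\,db$,
where
\[
s(b)=\log p(z,b),\qquad\phi(b)=s(b)+2x_0b,\qquad
a(b)=v(b)e^{s(b)/2}\vartheta(s(b)).
\]

We first bound the phase near a point $b_0\in\operatorname{supp}a$. Put
$\zeta=\gamma_{b_0}(z)$. Then $d(\zeta,x_0+i)\ge\rho/2$ and
$d(\zeta,\re\zeta+i)=|\log\im\zeta|\le\eps$. It follows that
\[
|\re\zeta-x_0|\ge\rho/4,\qquad
\tfrac12\le|\zeta|\le|\re\zeta-x_0|+Q+2 .
\]
Hence $|\re\zeta-x_0|\ge4c|\zeta|$ for some $c=c(\rho,Q)\in(0,1/8]$. By
\eqref{eq:p-identities},
\[
s(b_0+\xi)=\log\im\zeta-\log(1+\xi\zeta)-\log(1+\xi\overline\zeta).
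\]
This formula extends $s$ and $\phi$ holomorphically to the complex disc
$|\xi|\le c/|\zeta|$. There $|s'+2\re\zeta|\le4c|\zeta|$, and so
\begin{equation}\label{eq:phase-bounds}
|s'|\le3|\zeta|,\qquad|\phi'|\ge4c|\zeta| .
\end{equation}

In particular $\phi'\ne0$ on $\operatorname{supp}a$. Let
$\mathcal La=(a/\phi')'$. This operator is local, and $n$ integrations by
parts give
\[
|w(z)|\le R^{-n}\int_{\operatorname{supp}a}|\mathcal L^na|\,db .
\]
The value $\mathcal L^na(b_0)$ does not change if $v$ and $\vartheta$ are
replaced by their Taylor polynomials of degree $n$ at $b_0$ and $s(b_0)$.
The new amplitude is holomorphic in the disc around $b_0$ of radius
\[
d_0:=\frac{cn}{\eps R|\zeta|}\le\frac c{|\zeta|}.
\]
By (F2) and \eqref{eq:phase-bounds}, it is bounded there by
$e^{2cn}e^{1/4}e^{3cn}\le e^n$. By Cauchy's inequality, one application of
$\mathcal L$, with the radius reduced by $d_0/n$, multiplies the bound by
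at most
\[
\frac n{d_0}\cdot\frac1{4c|\zeta|}=\frac{\eps R}{4c^2}.
\]
Thus $R^{-n}|\mathcal L^na(b_0)|\le(e\eps/(4c^2))^n$. This is at most
$e^{-n}$ if we also require $\eps\le c^2/2$. Since the support of $a$ has
measure at most $1$, the lemma follows.
\end{proof}

\subsubsection{The quantitative estimate for waves}

We need two classical facts. The first is Hedlund's
theorem~\cite{Hedlund1936}: on a compact hyperbolic surface, every orbit of
the horocycle flow is dense in the unit tangent bundle. By compactness, a
given nonempty open subset of $M$ is therefore met by all sufficiently long
horocyclic arcs.

The second concerns the spherical transform; see
\cite[Chapter~1]{Iwaniec2002}. For $s\in\R$, let $\varphi_s$ be the
eigenfunction of $-\Delta$ on $\Hy$ with eigenvalue $1/4+s^2$ which is
radial about $i$ and equals $1$ at $i$. Then $\varphi_s=\varphi_{-s}$ and
$|\varphi_s|\le1$. If $F\in C_c^\infty(\Hy)$ is radial about $i$, then
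$\widetilde F(s):=\int_\Hy F\varphi_s$ decreases rapidly, and
\begin{gather}
\int_\Hy F\,p(\cdot,b)^{\frac12+is}
=\widetilde F(s)\,p(i,b)^{\frac12+is}
=\widetilde F(s)\,(1+b^2)^{-\frac12-is},\label{eq:mean-value}\\
F(i)=\frac1{4\pi}\int_\R\widetilde F(s)\,s\tanh(\pi s)\,ds .
\label{eq:inversion}
\end{gather}

\begin{proposition}\label{prop:wave}
Let $M$ be hyperbolic. There are $q,N_0,A_0,C\ge1$ such that, for every
integer $N\ge N_0$, every $R\ge A_0N$ and every $u\in H^1_*$,
\begin{equation}\label{eq:wave-N}
\norm{\Pi_Ru}\le CR^6\bigl(e^{qN}\Ocal_\tau(u)+e^{-N}\norm{u}_{H^1}\bigr),
\qquad\tau:=\tfrac12\log(R/N).
\end{equation}
\end{proposition}

\begin{proof}
By density, we may assume that $u\ne0$ is a finite sum of eigenfunctions.
Let $V(t)=e^{itD}u$.

\smallskip
\noindent\emph{Step 1. Choice of the constants.}
Choose $x_*\in\omega$ and $\rho\in(0,1]$, smaller than the injectivity
radius of $M$, such that $\omega$ contains the ball of radius $3\rho$
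around $x_*$. Given a covering $\varpi$, call $z\in\Hy$ \emph{good} if
$\varpi(z)$ is at distance less than $2\rho$ from $x_*$. If $z$ is good,
then $\varpi$ maps $\Ball(z,\rho)$ injectively into $\omega$. Apply
Hedlund's theorem to the ball of radius $\rho$ around $x_*$. We obtain
$\ell_0\ge2$, independent of $\varpi$, such that, with $\nu=\rho/\ell_0$,
\begin{equation}\label{eq:porosity}
\begin{gathered}
\text{every horocyclic arc of length $\ell_0$ in $\Hy$ contains}\\
\text{an arc of length $\nu\ell_0$ made of good points.}
\end{gathered}
\end{equation}

Let $\sigma=\eps(\rho,1)$, in the notation of Lemma~\ref{lem:packet}. Let
$Q,J_0$ be given by Proposition~\ref{prop:uncertainty} for
$\nu,\sigma,\ell_0$, and put
\[
\eps:=\min\{\sigma,\eps(\rho,Q\ell_0)\}.
\]
Fix $J\ge J_0$ such that the numbers in \eqref{eq:Kq} satisfy $q\ge3$ and
$K^{1/4}\ge2\ell_0/\eps$. All these constants depend only on $M$ and
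$\omega$. Set
\[
n:=qN,\qquad r:=e^{-\tau}=(N/R)^{1/2}.
\]
We choose $A_0$ so large that $R\ge A_0N$ implies
\begin{equation}\label{eq:r-small}
16qr^2\le\eps^2,\qquad(K+1)^2r^2\le\eps,\qquad\tau\ge K+Q\ell_0+2 .
\end{equation}
In particular $n\le\eps R$, $(K+1)N\le\eps R$ and $2Kr\le1$. Define
\[
\chi:=\chi_{K,n},\qquad\vartheta:=\chi_{\eps,n+1},\qquad
\vartheta_1:=\tfrac12(i\vartheta+\vartheta'/R),\qquad
G(s):=e^{iRs}\vartheta(s).
\]
By Lemma~\ref{lem:cutoff} and \eqref{eq:r-small},
\[
\chi\in\Ccal_n(K,N),\qquad
\vartheta,\vartheta_1\in\Ccal_n(\eps,\eps R),\qquad
G'(s)=2Re^{iRs}\vartheta_1(s).
\]

\smallskip
\noindent\emph{Step 2. The boundary function.}
Fix a covering $\varpi$. Let $\psi:\Hy\to[0,1]$ be smooth, radial about
$i$, equal to $1$ on $\Ball(i,3\tau)$ and supported in $\Ball(i,3\tau+1)$,
with $|\nabla\psi|\le2$. Let $W$ solve \eqref{eq:wave} on $\Hy$ with Cauchy
data $\psi\cdot(V(0)\circ\varpi)$ and
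$\psi\cdot(\partial_tV(0)\circ\varpi)$. By finite speed of propagation,
\begin{equation}\label{eq:finite-speed}
W(t)=V(t)\circ\varpi\ \text{ on }\Ball(i,2\tau),\qquad
\operatorname{supp}W(t)\subset\Ball(i,4\tau+1),\qquad|t|\le\tau .
\end{equation}
Let $\mathcal E(t)=\int_\Hy(|W|^2+|\nabla W|^2+|\partial_tW|^2)$. A point
of $M$ has at most $Ce^{3\tau}$ preimages in $\Ball(i,3\tau+1)$, so
$\mathcal E(0)\le Ce^{3\tau}\norm{u}_{H^1}^2$. The equation gives
$|\mathcal E'|\le2\mathcal E$. The ball $\Ball(i,4\tau+1)$ has area at most
$Ce^{4\tau}$, and $e^{2\tau}\le R$. Hence the Cauchy--Schwarz inequality
yields
\begin{equation}\label{eq:W-L1}
\norm{W(t)}_{L^1(\Hy)}+\norm{\partial_tW(t)}_{L^1(\Hy)}
\le CR^{5/2}\norm{u}_{H^1},\qquad|t|\le\tau .
\end{equation}

Let $E_b(t,z)=p(z,b)^{1/2}G(\log p(z,b)-t)$, and define
\begin{equation}\label{eq:f-definition}
f(b):=\int_\Hy\bigl(\partial_tW(t)\,E_b(t)-W(t)\,\partial_tE_b(t)\bigr),
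\qquad b\in\R .
\end{equation}
Both $W$ and $E_b$ solve \eqref{eq:wave}, and $W(t)$ has compact support.
By Green's formula, the smooth function $f$ does not depend on $t$. Put
\[
\Acal:=C'R^5\bigl(\norm{u}_{H^1}+e^n\Ocal_\tau(u)\bigr),\qquad
h(x):=\Acal^{-1}\chi(x)f(rx),
\]
where $C'=C'(M,\omega)$ is large. At $t=0$ we have $|E_b|\le2$ and
$|\partial_tE_b|\le4R$. Thus $|h|\le1$, by \eqref{eq:W-L1}.

We record one more bound. Let $z_*$ be good, with $d(z_*,i)\le2\tau-1$. Let
$w,w_1$ be functions bounded by $1$ on $\Hy$ and by $e^{-n}$ outside
$\Ball(z_*,\rho)$. Using \eqref{eq:finite-speed} in this ball and
\eqref{eq:W-L1} outside it, we get, for $C'$ large,
\begin{equation}\label{eq:good-packet}
R\,\Bigl|\int_\Hy\bigl(\partial_tW(t)\,w+2R\,W(t)\,w_1\bigr)\Bigr|
\le e^{-n}\Acal,\qquad|t|\le\tau .
\end{equation}

\smallskip
\noindent\emph{Step 3. The two families of holes.}
We check that $h$ satisfies the hypotheses of
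Proposition~\ref{prop:uncertainty}. With $\mathsf p=p(e^{-t}z,e^trx)$, the
identities \eqref{eq:p-identities} give
\begin{equation}\label{eq:rescaled-wave}
\begin{aligned}
E_{rx}(t,z)&=e^{t/2}\,\mathsf p^{\frac12+iR}\,\vartheta(\log\mathsf p),\\
-\partial_tE_{rx}(t,z)&=2R\,e^{t/2}\,\mathsf p^{\frac12+iR}\,
\vartheta_1(\log\mathsf p).
\end{aligned}
\end{equation}

For (a), let $v\in\Ccal_n(\sigma,KN)$ and $x_1\in\R$. The integral in (a)
vanishes if $|x_1|>K+1$, so assume $|x_1|\le K+1$. Evaluate
\eqref{eq:f-definition} at $t=\tau$, and substitute $x=x_1+b$. Then
$\mathsf p=p(\gamma_{x_1}(rz),b)$. By (F1), the amplitude
$\chi(x_1+b)v(b)$ belongs to $\Ccal_n(\sigma,\sigma R)$. Hence
\[
\Acal\int_\R h(x)v(x-x_1)\,dx
=e^{\tau/2}\int_\Hy\bigl(\partial_tW(\tau)\,w+2R\,W(\tau)\,w_1\bigr),
\]
where $w,w_1$ are packets of the form \eqref{eq:packet} with $x_0=0$,
composed with the isometry $z\mapsto\gamma_{x_1}(rz)$. By
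Lemma~\ref{lem:packet}, they are bounded by $1$, and by $e^{-n}$ outside
the ball of radius $\rho$ around
\[
z_*(x_1):=r^{-1}\gamma_{-x_1}(i).
\]
We have $d(z_*(x_1),i)\le\tau+|x_1|\le2\tau-1$ and $e^{\tau/2}\le R$. By
\eqref{eq:good-packet}, the inequality in (a) therefore holds whenever
$z_*(x_1)$ is good. Since $-1/z_*(x_1)=r(x_1+i)$, the curve
$x_1\mapsto z_*(x_1)$ is a horocycle with unit speed. So (a) follows from
\eqref{eq:porosity}.

For (b), let $I$ be $(K,Q)$-admissible and let $y\in I$. Put
$\ell=|I|/\ell_0$, so that $2/\eps\le\ell\le K$. Evaluate
\eqref{eq:f-definition} at the time $t\in[-\tau,0]$ given by
$e^t=\ell r/2$, and substitute $b=e^trx=\ell r^2x/2$. Then
$\mathsf p=p(e^{-t}z,b)$ and
\[
e^{-iNyx}=e^{2iRx_0b},\qquad x_0:=-y/\ell,\qquad|x_0|\le Q\ell_0 .
\]
The amplitude $\chi(2b/(\ell r^2))$ belongs to
$\Ccal_n(K^2r^2,2R/\ell)\subset\Ccal_n(\eps,\eps R)$. Hence
\[
\Acal\,\widehat h(Ny)=\frac{2e^{t/2}}{\ell r^2}
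\int_\Hy\bigl(\partial_tW(t)\,w+2R\,W(t)\,w_1\bigr),
\]
where $w,w_1$ are packets of the form \eqref{eq:packet} composed with
$z\mapsto e^{-t}z$. Lemma~\ref{lem:packet} applies again, and the center of
the ball is now
\[
z_*(y):=e^t(-y/\ell+i).
\]
We have $d(z_*(y),i)\le\tau+Q\ell_0\le2\tau-1$, and the factor in front of
the integral is at most $r^{-2}\le R$. By \eqref{eq:good-packet},
$|\widehat h(Ny)|\le e^{-n}$ whenever $z_*(y)$ is good. As $y$ runs through
$I$, this point runs at constant speed through a horocyclic arc of length
$|I|/\ell=\ell_0$. So (b) also follows from \eqref{eq:porosity}.

Proposition~\ref{prop:uncertainty} and $r\le1$ now give
\begin{equation}\label{eq:f-average}
\Bigl|\int_\R\chi(b/r)f(b)\,db\Bigr|\le e^{-N}\Acal ,
\end{equation}
for every covering $\varpi$.

\smallskip
\noindent\emph{Step 4. Averaging over rotations.}
If $\varpi$ is composed with a rotation about $i$, then $W$ is composed
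with the same rotation. Therefore \eqref{eq:f-average} remains true when
$W$ is replaced in \eqref{eq:f-definition} by its rotational average
$W^\sharp$. Let $\widetilde W(t,s)$ be the spherical transform of
$W^\sharp(t)$, and set
\begin{gather*}
a(s):=\partial_t\widetilde W(0,s)+is\,\widetilde W(0,s),\\
\mathcal J(s):=\int_\R\chi(b/r)(1+b^2)^{-\frac12-is}\,db,\qquad
\Theta(s):=\widehat G(s)\mathcal J(s).
\end{gather*}
Insert the Fourier inversion formula for $G$ into \eqref{eq:f-definition}
at $t=0$, and use \eqref{eq:mean-value}. The averaged form of
\eqref{eq:f-average} becomes
\begin{equation}\label{eq:Theta-a}
\Bigl|\frac1{2\pi}\int_\R\Theta(s)a(s)\,ds\Bigr|\le e^{-N}\Acal .
\end{equation}

On the other hand, $\partial_t^2\widetilde W=-s^2\widetilde W$ and
$\widetilde W$ is even in $s$. Hence
$2is\,\widetilde W(t,s)=a(s)e^{ist}-a(-s)e^{-ist}$. By
\eqref{eq:finite-speed} and \eqref{eq:inversion},
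\[
V(t,\varpi(i))=W^\sharp(t,i)
=\frac1{4\pi i}\int_\R a(s)e^{ist}\tanh(\pi s)\,ds,\qquad|t|\le1 .
\]
Since $\eps+\log(1+K^2r^2)\le1$, we can write
$\Theta(s)=\int e^{ist}\,d\mathfrak m(t)$ for a finite complex measure
$\mathfrak m$ on $[-1,1]$. Integrating the last identity against
$\mathfrak m$ gives
\begin{equation}\label{eq:Theta-D}
(\Theta(D)u)(\varpi(i))
=\frac1{4\pi i}\int_\R\Theta(s)a(s)\tanh(\pi s)\,ds .
\end{equation}

We compare the integrals in \eqref{eq:Theta-a} and \eqref{eq:Theta-D}. By
\eqref{eq:W-L1}, $|a(s)|\le C(1+|s|)R^{5/2}\norm{u}_{H^1}$. Also
$|\mathcal J|\le1$ and $\widehat G(s)=\widehat\vartheta(s-R)$. For
$s\le R/2$, we deduce from $n\ge3$ and $2\eps\le1/e$ that
\[
|\Theta(s)|\le\Bigl(\frac{\eps R}{R-s}\Bigr)^n
\le e^{-n}\Bigl(\frac R{R-s}\Bigr)^3 .
\]
For $s\ge R/2$, we use $|\Theta|\le1$, $1-\tanh(\pi s)\le2e^{-2\pi s}$ and
$n\le R$. Altogether,
\[
\int_\R|\Theta(s)a(s)|\,|1-\tanh(\pi s)|\,ds
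\le CR^{9/2}e^{-n}\norm{u}_{H^1}\le Ce^{-N}\Acal .
\]
Every point of $M$ equals $\varpi(i)$ for some covering. Therefore
\begin{equation}\label{eq:Theta-bound}
\norm{\Theta(D)u}\le C\norm{\Theta(D)u}_{L^\infty(M)}\le Ce^{-N}\Acal .
\end{equation}

\smallskip
\noindent\emph{Step 5. A lower bound for $\Theta$.}
Let $|s-R|\le1$. Then
$\widehat G(s)=\int\vartheta(t)\cos((s-R)t)\,dt\ge\eps/2$. By
Lemma~\ref{lem:cutoff}, $\chi(\cdot/r)$ is an average of the functions
$\one_{[-l,l]}$ over $l\in[Kr/2,Kr]$, with respect to a probability
measure. For such $l$, the substitution
$\xi=\operatorname{sgn}(b)\sqrt{\log(1+b^2)}$ gives
\[
\int_{-l}^l(1+b^2)^{-\frac12-is}\,db
=\int_{-l'}^{l'}e^{-is\xi^2}\bigl(1+\xi\alpha(\xi)\bigr)\,d\xi ,
\]
where $\alpha$ is a fixed smooth function and $r\le l'\le1$. One
integration by parts shows that the term with $\alpha$ is $O(1/s)$. The
other term is a Fresnel integral, equal to
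$e^{-i\pi/4}\sqrt{\pi/s}+O(1/(sl'))$. Since $Rr=\sqrt{RN}$, we obtain
\[
\mathcal J(s)=e^{-i\pi/4}\sqrt{\pi/s}+O\bigl((RN)^{-1/2}\bigr).
\]
Thus $|\Theta(s)|\ge\frac\eps2R^{-1/2}$ when $N\ge N_0$ and $N_0$ is large.
With \eqref{eq:Theta-bound}, this gives
$\norm{\Pi_Ru}\le CR^{1/2}e^{-N}\Acal$, which implies \eqref{eq:wave-N}.
\end{proof}

\subsection{Three frequency ranges and the upper bound}
\label{sec:ranges}

In this subsection $M$ is an Anosov surface, $0<T\le1$, and $u$ is a finite
sum of eigenfunctions. We write
\[
\Scal_T(u):=\Bigl(\int_{-T}^T\norm{BU(t)u}^2\,dt\Bigr)^{1/2},\qquad
\Pi_{\le\Lambda}:=\one_{[0,\Lambda^2]}(P).
\]
Finite-order cutoffs in the energy variable allow us to localize the
observation in frequency with an exponentially small error.

\begin{lemma}\label{lem:transfer}
Let $n\ge2$, and let $\Phi\in C_c^\infty(\R)$ be supported in an interval
of length $S$. If $|\Phi^{(k)}|\le(T/e)^k$ for $0\le k\le n$, then
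\[
\norm{B\Phi(P)u}\le S\bigl(\Scal_T(u)+e^{-n}\norm{u}\bigr).
\]
\end{lemma}

\begin{proof}
We have
\[
\Phi(P)=\frac1{2\pi}\int_\R\widehat\Phi(t)U(-t)\,dt,\qquad
|\widehat\Phi(t)|\le S\min\Bigl\{1,\Bigl(\frac T{e|t|}\Bigr)^n\Bigr\}.
\]
Apply the Cauchy--Schwarz inequality for $|t|\le T$, and the bound
$\norm{BU(-t)u}\le\norm{u}$ for $|t|>T$.
\end{proof}

For low frequencies we use the Lebeau--Robbiano spectral inequality
\cite{LR1995,JL1999}: there is $C>0$ such that
\begin{equation}\label{eq:spectral-inequality}
\norm{v}\le e^{C\Lambda}\norm{Bv},\qquad
v=\Pi_{\le\Lambda}v,\quad\Lambda\ge1 .
\end{equation}

\begin{lemma}[Low frequencies]\label{lem:low}
There are $A_1,C\ge1$ such that
\[
\norm{\Pi_{\le\Lambda}u}\le e^{C\Lambda}\Scal_T(u)+e^{-\Lambda}\norm{u},
\qquad\Lambda\ge A_1/T .
\]
\end{lemma}

\begin{proof}
Let $n=\lfloor\Lambda^2T/11\rfloor$, which is at least $2$ if $A_1\ge5$.
The function $\Phi(\lambda)=\chi_{2,n}(\lambda/\Lambda^2)$ equals $1$ on
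$[0,\Lambda^2]$, and $|\Phi^{(k)}|\le(4n/\Lambda^2)^k\le(T/e)^k$ for
$k\le n$. By \eqref{eq:spectral-inequality} and Lemma~\ref{lem:transfer},
\[
\norm{\Pi_{\le\Lambda}u}\le\norm{\Phi(P)u}
\le4\Lambda^2e^{2C\Lambda}
\bigl(\Scal_T(u)+e^{1-A_1\Lambda/11}\norm{u}\bigr).
\]
It suffices to take $A_1$ large.
\end{proof}

The next lemma is the only step of this subsection which needs constant
curvature.

\begin{lemma}[Intermediate frequencies]\label{lem:middle}
Let $M$ be hyperbolic, and let $q,N_0$ be as in
Proposition~\ref{prop:wave}. There are $A_2,C\ge1$ such that, if
$N:=\lceil1/T\rceil\ge N_0$, then
\[
\norm{\Pi_Ru}\le CR^9\bigl(e^{qN}\Scal_T(u)+e^{-N}\norm{u}\bigr),
\qquad R\ge A_2N .
\]
\end{lemma}

\begin{proof}
Take $A_2=\max\{A_0,e^4,4(q+1)\}$. Then $\tau=\frac12\log(R/N)\ge2$, and so
\begin{equation}\label{eq:enough-time}
RT\ge R/N=e^{2\tau}\ge7e\tau .
\end{equation}
Let $n_1=\lfloor R/4\rfloor$, $g(\xi)=\chi_{1/2,n_1}(\xi-1)$ and
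$v=g(D^2/R^2)u$. Then
\[
v\in H^1_*,\qquad\Pi_Rv=\Pi_Ru,\qquad\norm{v}_{H^1}\le CR\norm{u}.
\]
For $j\in\{0,1\}$ and $|t|\le\tau$, we have
$\partial_t^je^{itD}v=2(iR)^j\Phi(P)u$, where
\[
\Phi(\lambda):=\tfrac12\,\xi^{j/2}e^{itR\sqrt\xi}\,g(\xi),\qquad
\xi=\frac{\lambda-1/4}{R^2}.
\]

Let $1\le k\le n_1$. On the complex disc of radius $k/(\tau R)\le1/4$
around a point of $[1/2,3/2]$, we have $|\sqrt\xi|\le2$ and
$|\im\sqrt\xi|\le k/(\tau R)$. By Cauchy's inequality, the $k$th derivative
of $\frac12\xi^{j/2}e^{itR\sqrt\xi}$ on $[1/2,3/2]$ is bounded by
\[
k!\,(\tau R/k)^ke^k\le(3\tau R)^k .
\]
The function itself is bounded by $1$ there, and $|g^{(k)}|\le(4R)^k$. By
(F1) and \eqref{eq:enough-time},
\[
|\Phi^{(k)}|\le(7\tau/R)^k\le(T/e)^k,\qquad0\le k\le n_1 .
\]
Lemma~\ref{lem:transfer}, with $S=R^2$, now gives
\[
\Ocal_\tau(v)\le4R^3\bigl(\Scal_T(u)+e^{1-R/4}\norm{u}\bigr).
\]
Apply Proposition~\ref{prop:wave} to $v$, and note that
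$qN-R/4\le-N$.
\end{proof}

For high frequencies we use \cite[Theorem~2]{DJN2022}, which in constant
curvature is due to \cite{DJ2018}. Applied to a smooth function supported
in $\omega$, it gives $C,\lambda_0>1$ such that
\begin{equation}\label{eq:resolvent}
\norm{v}\le C\norm{Bv}
+C\,\frac{\log\lambda}{\sqrt\lambda}\,\norm{(P-\lambda)v},
\qquad v\in H^2(M),\quad\lambda\ge\lambda_0 .
\end{equation}
We pass to the evolution equation by the Fourier transform argument of Burq
and Zworski~\cite{BZ2004}, keeping track of $T$.

\begin{lemma}[High frequencies]\label{lem:high}
There are $A_3,C\ge1$ such that, for all small $T>0$,
\[
\norm{u}\le2\norm{\Pi_{\le\Lambda_T}u}+CT^{-1/2}\Scal_T(u),
\qquad\Lambda_T:=\frac{A_3}T\log\frac1T .
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_T$. Fix $\psi\in C_c^\infty(-1,1)$ with
$\norm{\psi}_{L^2(\R)}=1$, and set
\[
v_\lambda:=(2\pi T)^{-1/2}\int_\R\psi(t/T)e^{it\lambda}U(t)u\,dt,
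\qquad\lambda\in\R .
\]
Plancherel's theorem and an integration by parts give
\begin{align*}
\int_\R\norm{v_\lambda}^2d\lambda&=\norm{u}^2,&
\int_\R\norm{\Pi_{\le\Lambda}v_\lambda}^2d\lambda
&=\norm{\Pi_{\le\Lambda}u}^2,\\
\int_\R\norm{Bv_\lambda}^2d\lambda&\le\frac CT\,\Scal_T(u)^2,&
\int_\R\norm{(P-\lambda)v_\lambda}^2d\lambda&\le\frac C{T^2}\norm{u}^2 .
\end{align*}
For $\lambda\ge\Lambda^2/2$ we bound $\norm{v_\lambda}$ by
\eqref{eq:resolvent}. For $\lambda<\Lambda^2/2$, the spectral theorem gives
\[
\norm{v_\lambda}^2\le\norm{\Pi_{\le\Lambda}v_\lambda}^2
+4\Lambda^{-4}\norm{(P-\lambda)v_\lambda}^2 .
\]
Integrating in $\lambda$, we find
\[
\norm{u}^2\le\norm{\Pi_{\le\Lambda}u}^2+\frac CT\,\Scal_T(u)^2
+C\Bigl(\frac{\log\Lambda}{\Lambda T}\Bigr)^2\norm{u}^2 ,
\]
where $C$ does not depend on $A_3$. For small $T$, we have
$\log\Lambda/(\Lambda T)\le2/A_3$. Choose $A_3$ with $4C/A_3^2\le1/2$, and
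absorb the last term.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:anosov},
and~\ref{thm:wave}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Proposition~\ref{prop:lower}. For the upper bound, let
$T$ be small and let $u$ be a finite sum of eigenfunctions. Put
\[
N=\lceil1/T\rceil,\qquad\Lambda_1=\max\{A_1,A_2+1\}\,N .
\]
If $\Lambda_1^2<\lambda\le\Lambda_T^2$, then
$\sqrt{\lambda-1/4}\in[A_2N,\Lambda_T]$. This interval is covered by at
most $\Lambda_T$ intervals $[R-1,R+1]$ with $A_2N\le R\le\Lambda_T$. Apply
Lemma~\ref{lem:low} with $\Lambda=\Lambda_1$, and Lemma~\ref{lem:middle}
for each of these $R$. We get
\[
\norm{\Pi_{\le\Lambda_T}u}
\le\bigl(e^{C\Lambda_1}+C\Lambda_T^{10}e^{qN}\bigr)\Scal_T(u)
+\bigl(e^{-\Lambda_1}+C\Lambda_T^{10}e^{-N}\bigr)\norm{u}.
\]
For small $T$ we have $\Lambda_T\le T^{-2}$. Hence the first coefficient is
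at most $e^{C/T}$, and the second is at most $1/4$. By
Lemma~\ref{lem:high},
\[
\norm{u}\le e^{C/T}\Scal_T(u),
\]
with a larger $C$. By density this holds for all $u\in L^2(M)$. Replacing
$u$ by $U(T)u$ gives $C(2T)\le e^{2C/T}$, which proves
\eqref{eq:main-upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
For small $T$, Lemma~\ref{lem:low} applies with $\Lambda=\Lambda_T$, and
$e^{-\Lambda_T}\le1/4$. Together with Lemma~\ref{lem:high}, it gives
$\norm{u}\le e^{C\Lambda_T}\Scal_T(u)$. We conclude by density and
translation in time, as above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
Let $\tau_0=\frac12\log(2A_0)$ and $\tau\ge\tau_0$. If $Re^{-2\tau}<N_0$,
then \eqref{eq:wave-main} holds for any $C\ge e^{N_0}$, because
$\norm{\Pi_Ru}\le\norm{u}_{H^1}$. Otherwise let
$N=\lceil Re^{-2\tau}\rceil$. Then
\[
N_0\le Re^{-2\tau}\le N\le2Re^{-2\tau},\qquad
A_0\le R/N\le e^{2\tau}.
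\]
Since $\Ocal_\tau(u)$ is nondecreasing in $\tau$, the estimate follows from
Proposition~\ref{prop:wave}.
\end{proof}

\section{Applications to Control and Stabilization}
\label{sec:applications}

We draw two consequences for the system \eqref{eq:schrodinger}. One
concerns controls acting in a short time, and the other concerns feedbacks
producing a large decay rate.

\subsection{Fast controls}

Let $\mathcal K(T)$ be the smallest constant with the following property.
For all $y_0,y_1\in L^2(M)$, there is a control $f$ such that the solution
of \eqref{eq:schrodinger} satisfies $y(T)=y_1$, and
\[
\norm{f}_{L^2((0,T)\times M)}\le\mathcal K(T)\norm{y_1-U(T)y_0}.
\]

\begin{corollary}\label{cor:control}
Let $M$ be a hyperbolic surface, and let $\omega$ be a nonempty open set
with $\overline\omega\ne M$. There are $c,C,T_0>0$ such that
\[
e^{c/T}\le\mathcal K(T)\le e^{C/T},\qquad0<T\le T_0 .
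\]
\end{corollary}

\begin{proof}
The adjoint of the map $f\mapsto\int_0^TU(T-t)Bf(t)\,dt$ sends $u$ to the
function $t\mapsto BU(t)U(-T)u$. By \eqref{eq:observability}, the best
lower bound of this adjoint is $C(T)^{-1/2}$. Hence the map is onto, and
its right inverse of minimal norm has norm $C(T)^{1/2}$. So
$\mathcal K(T)=C(T)^{1/2}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Optimal stabilization prefactors}

Following \cite{HQW2026}, define
\[
\ChatS(\delta):=\inf_F\ \sup_{t\ge0}\ e^{\delta t}
\bigl\|e^{t(i\Delta+BF)}\bigr\|_{L^2(M)\to L^2(M)},\qquad\delta>0,
\]
where $F$ runs over the bounded operators on $L^2(M)$.
Theorem~\ref{thm:main} supplies the observability hypothesis of that paper
on hyperbolic surfaces, and the argument given there then applies.

\begin{corollary}\label{cor:prefactor}
Let $M$ be a hyperbolic surface, and let $\omega$ be a nonempty open set
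with $\overline\omega\ne M$. There are $c,C,\delta_0>0$ such that
\[
e^{c\sqrt\delta}\le\ChatS(\delta)\le e^{C\sqrt\delta},
\qquad\delta\ge\delta_0 .
\]
On an Anosov surface, $\ChatS(\delta)\le e^{C\sqrt{\delta\log\delta}}$ for
large $\delta$, for every nonempty open set $\omega$.
\end{corollary}

\begin{proof}
Consider the Gramian
$N_\delta=\int_0^\infty e^{-\delta t}U(-t)BU(t)\,dt$. By
\eqref{eq:observability},
\[
C(T)^{-1}e^{-\delta T}I\le N_\delta\le\delta^{-1}I,\qquad T>0 .
\]
We use \cite[Proposition~2.7]{HQW2026}, which holds for any skew-adjoint
generator and any bounded control operator. It states that, when $N_\delta$
is boundedly invertible, the feedback $F=-BN_\delta^{-1}$ satisfies
\[
e^{t(i\Delta+BF)}=e^{-\delta t}N_\delta U(t)N_\delta^{-1},\qquad t\ge0 .
\]
Thus $\ChatS(\delta)\le\delta^{-1}C(T)e^{\delta T}$. The two upper bounds
follow by taking $T=\delta^{-1/2}$ in Theorem~\ref{thm:main}, and
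$T=(\delta^{-1}\log\delta)^{1/2}$ in Theorem~\ref{thm:anosov}.

For the lower bound, suppose that
$\|e^{t(i\Delta+BF)}\|\le C_Fe^{-\delta t}$ for all $t\ge0$. The adjoint
generator $\mathcal G=-i\Delta+F^*B$ then satisfies
$\|\mathcal G^{-n}\|\le C_F\delta^{-n}$ for all $n\ge1$, by the
Hille--Yosida estimates. Let $\phi_n$ be given by Lemma~\ref{lem:chain}.
Since $B\Delta^j\phi_n=0$ for all $j\ge0$, we have
$\mathcal G^n\phi_n=(-i\Delta)^n\phi_n$. Therefore
\[
1=\norm{\phi_n}\le C_F\,\delta^{-n}(C_0n)^{2n}.
\]
The choice $n=\lfloor\sqrt\delta/(eC_0)\rfloor$ gives $C_F\ge e^{2n}$, for
every such feedback $F$.
\end{proof}

\end{document}
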